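\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\def\PP{\mathbf P}
\def\AA{\mathbf A}
\def\Gm{\mathbf G_m}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\TT{\mathbb T}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}

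\title{The degrees of subvarieties of hypersurfaces\linebreak and sums of independent forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a smooth hypersurface of degree $d$ and dimension $n$, every subvariety of dimension greater than $n/2$ has degree divisible by $d$. Below the middle dimension, homology imposes no such condition. We show that on a very general hypersurface of any degree $d\geq 3$, the divisibility persists down to dimension $(\frac12-\eps)n+6$, for an absolute constant $\eps>0$. Thus, for every fixed $d\ge 3$ and all large $n$, the integral Hodge conjecture fails for these Fano hypersurfaces in a positive proportion of all cohomological degrees. The proof studies the equivariant motive of the Milnor fiber of a sum of algebraically independent forms.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$. It has been known since Lefschetz that the subvarieties of $X$ of dimension $k>n/2$ have degree divisible by $d$. When $X$ is very general, the Noether--Lefschetz theorem extends this to $k=n/2$, with a few exceptions. For $k<n/2$ the situation is quite different: the group $H_{2k}(X,\ZZ)$ is generated by a class of degree one. This is a Hodge class, and $d$ times it is the class of a linear section. Whether it is algebraic is one of the simplest instances of the integral Hodge conjecture.

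Griffiths and Harris conjectured that all curves on a very general threefold of degree $d\geq 6$ in $\PP^4$ have degree divisible by $d$ \cite{GH}. Koll\'ar obtained divisibility results of this kind by degenerating $X$ to a generic projection \cite{trento}. His method was developed by several authors, see \cite{totaro,paulsen} and the references therein. In particular, Paulsen proved that for each $n\ge 3$ there is a set of degrees $d$ of positive density for which $d$ divides the degree of every positive-dimensional subvariety. These results need $d$ to be large with respect to $n$.

When $d$ is fixed and $n$ grows, the hypersurface becomes Fano, and it contains linear spaces of larger and larger dimension. The integral Hodge conjecture holds for cubic fourfolds and fivefolds \cite{voisin07,FT}. It can fail for other rationally connected varieties \cite{CTV,schreieder}, but for general Fano hypersurfaces the algebraicity of the classes of degree one was recently pointed out as unknown by Voisin \cite[Remark 5.3]{voisin26}.

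In this paper we prove that, in every fixed degree, the divisibility goes on far below the middle dimension, over a range of length proportional to $n$.

\begin{theorem*}[Theorem \ref{main}]
Let $X\subset\PP^{n+1}$ be a very general complex hypersurface of degree $d\geq 3$. Let $\eps=\frac1{180},\frac1{88},\frac1{75}$ for $d=3,4,5$ respectively, and $\eps=\frac1{54}$ for $d\geq 6$. Then every subvariety of $X$ of dimension
\[
k\geq \Big(\frac12-\eps\Big)n+6
\]
has degree divisible by $d$.
\end{theorem*}

This determines the algebraic classes in the whole range, and the defect is as large as it can be.

\begin{corollary*}[Corollary \ref{hodge}]
For $(\frac12-\eps)n+6\leq k<n/2$, the group of integral Hodge classes in $H^{2n-2k}(X,\ZZ)$ modulo algebraic classes is $\ZZ/d$.
\end{corollary*}

Let us describe the argument. The group $\mu_d$ acts freely on the Milnor fiber $V_F=\{F=1\}$ of an equation $F$ of $X$. A subvariety whose degree is not divisible by $d$ forces a nonzero class of the group cohomology of $\mu_d$ to vanish on $V_F$. Topology forbids this as long as $V_F$ is connected enough, and this accounts for the range $k>n/2$. In Section \ref{vanishing} we formulate the same obstruction in the category of motives with finite coefficients, where one can also take weights into account. The necessary background is in Section \ref{classical}.

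We then take for $F$ a sum of algebraically independent forms in disjoint sets of $N$ variables, where $N\leq 12$. Its Milnor fiber is the join of those of the summands. In Section \ref{model} we show that the relevant homology class of each summand is a sum of cycles coming from a very degenerate form. These cycles have weight larger than $N/2$. Up to terms of large weight, each summand thus behaves as if its connectivity were higher by one. In Section \ref{sums} we prove that these gains add up, and in Section \ref{last} we draw the consequences.

Several of these ideas have a history. The additivity of connectivity under joins is a standard tool around the Borsuk--Ulam theorem \cite{matousek}. Spreading a cycle over an arbitrary cover of the parameter space is the basic step in Nori's work \cite{nori}. Degenerations and monodromy with finite coefficients were used to constrain algebraic cycles by Bloch and Esnault \cite{BE}, and more recently in \cite{EGS}. Degenerating one very general factor while the others stay fixed goes back to Gabber \cite[Appendix]{gabber}; see also \cite{BO}.

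\section{Classical facts}\label{classical}

\begin{notation}
We fix $d\geq 3$. We let $R=\ZZ/d$ and $G=\mu_d(\CC)$, and we write $RG$ for the group algebra. All forms have degree $d$. We denote by $S_N$ the affine space of forms in $N$ variables, and by $S_N^\circ$ the open subset of nonsingular ones. A nonzero $F\in S_N$ defines
\[
X_F=\{F=0\}\subset\PP^{N-1},\qquad U_F=\PP^{N-1}\setminus X_F,\qquad V_F=\{F=1\}\subset\AA^N.
\]
The group $G$ acts freely on $V_F$, with quotient $U_F$. The sum of two forms in disjoint sets of variables is written $F\oplus F'$. An element of a lattice is \emph{indivisible} if no prime number divides it.
\end{notation}

\subsection{Milnor fibers}\label{milnor}

By Euler's identity, the varieties $V_F$ form a smooth family over the whole of $S_N$. Over $S_N^\circ$ this family is topologically locally trivial, compatibly with $G$, and its fibers have the homotopy type of a bouquet of $(N-1)$-spheres \cite{milnor}.

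Let $F_0$ be any form and let $\gamma\in H_i(V_{F_0},\ZZ)$. Since the family is a submersion, it is a product near a compact set carrying $\gamma$. So $\gamma$ defines classes in $H_i(V_F,\ZZ)$ for all $F$ in a small ball around $F_0$. We call them the \emph{nearby classes}. They do not depend on the choices once the ball is small enough, and they are locally constant on the connected set of nonsingular forms in the ball.

Let $\Phi=\{u^d+v^d=1\}\subset\AA^2$. For two forms $F,F'$ there is a morphism
\begin{equation}\label{mu}
\mu: V_F\times V_{F'}\times\Phi\longrightarrow V_{F\oplus F'},\qquad (x,x',u,v)\longmapsto (ux,vx').
\end{equation}
It is $G$-equivariant for the trivial action on $\Phi$. Let $\alpha\subset\Phi(\CC)$ be the real arc $u,v\geq 0$, which joins $(1,0)$ to $(0,1)$. The following is the Thom--Sebastiani theorem, in the form given in \cite{oka}.

\begin{theorem}\label{join}
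The restriction of $\mu$ to $V_F\times V_{F'}\times\alpha$ induces a homotopy equivalence from the join $V_F*V_{F'}$ to $V_{F\oplus F'}$.
\end{theorem}

For nonsingular forms, the reduced homology of $V_{F\oplus F'}$ is therefore the tensor product of those of $V_F$ and $V_{F'}$, shifted by one, with the diagonal action of $G$.

\subsection{Vanishing cycles}

Let $N\geq 4$ be even and $F\in S_N^\circ$. Let $\Lambda$ be the kernel of the map $H_{N-2}(X_F,\ZZ)\to H_{N-2}(\PP^{N-1},\ZZ)$. We refer to \cite{lamotke} for the next statements.

\begin{theorem}\label{lefschetz}
The lattice $H_{N-2}(X_F,\ZZ)$ is unimodular and surjects onto $H_{N-2}(\PP^{N-1},\ZZ)$. The sublattice $\Lambda$ is generated by the vanishing cycles. Up to sign, these form a single orbit under $\pi_1(S_N^\circ,F)$. Each vanishing cycle $\delta$ has square $\pm2$, and the reflection $s_\delta:x\mapsto x\mp(x\cdot\delta)\delta$ is a monodromy transformation.
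\end{theorem}

Hence the class $\eta$ of a linear section is indivisible, of square $d$, and $\Lambda=\eta^\perp$. The dual lattice is $\Lambda^\vee=H_{N-2}(X_F,\ZZ)/\ZZ\eta$, and $\Lambda$ has index $d$ in it. Since $H_{N-1}(\PP^{N-1},\ZZ)=0$, the Gysin sequence gives an isomorphism, compatible with monodromy,
\begin{equation}\label{tube}
H_{N-1}(U_F,\ZZ)\simeq\Lambda^\vee .
\end{equation}

\subsection{Motives with finite coefficients}

Let $K$ be an algebraically closed subfield of $\CC$. We denote by $\DM(K)$ Voevodsky's category of effective motives over $K$ with coefficients in $R$ \cite{MVW}. We use its usual enhancement as a stable symmetric monoidal $\infty$-category, given by the model structures of \cite{CD}. Cones and pushouts are taken in this sense. The unit is $R$, and $M(W)$ is the motive of a smooth variety $W$. A motive is \emph{geometric} if it lies in the thick subcategory generated by the $M(W)$.

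\begin{theorem}\label{motives}
Let $W$ be a smooth variety over $K$.
\begin{enumerate}
\item There are natural isomorphisms with the higher Chow groups
\[
\Hom(M(W),R(j)[i])\simeq \CH^j(W,2j-i;R).
\]
This group is $\CH^j(W)/d$ for $i=2j$, and it vanishes for $i<0$.
\item Let $\tau$ be a generator of $\Hom(R,R(1))=\mu_d(K)$. The group $\Hom(R(l),R(j)[i])$ vanishes unless $i=0$ and $l\leq j$. In that case it is free over $R$ with basis $\tau^{j-l}$.
\item There is an exact symmetric monoidal functor $\rho:\DM(K)\to D(R)$, the Betti realization, sending $M(W)$ to the singular chain complex of $W(\CC)$. For geometric $A$, it induces a quasi-isomorphism $\RHom(R,A)\to\rho(A)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For 1., see \cite[Lectures 14 and 19]{MVW}. The vanishing follows from the comparison with \'etale cohomology for $i\leq j$, a consequence of the norm residue theorem \cite{voevodsky11}. Statement 2.\ follows from \cite{suslin} and the cancellation theorem \cite{voevodsky10}. Statement 3.\ is the theorem of Suslin and Voevodsky \cite{SV}; see also \cite[Lectures 9 and 10]{MVW}, and \cite{lecomte} for the realization.
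\end{proof}

We fix $\tau$ over $\overline\QQ$. For geometric $A$ we write
\[
H_i(A)=\Hom(R[i],A)=H_i(\rho A).
\]
A class in $H_i(A)$ is \emph{divisible by $\tau^w$} if it factors through $\tau^w:R[i]\to R(w)[i]$. Such classes form a subgroup, and they are preserved by morphisms of motives. The exponents add under tensor products.

\begin{lemma}\label{twist}
If $A$ is geometric, every class in $H_i(A(w))$ is divisible by $\tau^w$.
\end{lemma}

\begin{proof}
By Theorem \ref{motives}, $\rho(\tau)$ is an isomorphism. So every class has the form $x\otimes\tau^w$ with $x\in H_i(A)$.
\end{proof}

\subsection{Group actions}

A \emph{$G$-motive} is a functor $BG\to\DM(K)$. It is geometric if its underlying motive is. A smooth $G$-variety defines a $G$-motive. Tensor products carry the diagonal action, and $R(j)$ carries the trivial one. The complex of equivariant morphisms is
\[
\RHom_G(A,A')=\mathrm R\Gamma(G,\RHom(A,A')).
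\]
We will use three formal consequences.
\begin{itemize}
\item If $\Hom(A,A'[i])=0$ for all $i\leq m$, then $\Hom_G(A,A'[m])=0$.
\item We have $\Hom_G(RG\otimes A,A')=\Hom(A,A')$.
\item The functor $\mathrm R\Gamma(G,-)$ commutes with filtered colimits of complexes whose cohomology is uniformly bounded below.
\end{itemize}

\section{The vanishing motive of a form}\label{vanishing}

\subsection{An obstruction to the existence of cycles}

A \emph{pointed} $G$-motive is a $G$-motive $A$ with an equivariant morphism $e:R\to A$. Tensor products of pointed $G$-motives are pointed. For $j\geq 1$ we have
\[
\Hom_G(R,R(j)[2j])=H^{2j}(G,R)\,\tau^j\simeq\ZZ/d,
\]
independently of $K$. We consider its subgroup
\[
D^j(A)=\mathrm{Im}\big(e^*:\Hom_G(A,R(j)[2j])\to\Hom_G(R,R(j)[2j])\big).
\]
An equivariant morphism $A'\to A$ is \emph{pointed} if it respects the base points up to equivariant homotopy. If there is such a morphism, then
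\begin{equation}\label{monotone}
D^j(A)\subset D^j(A').
\end{equation}

The \emph{vanishing motive} of a nonzero form $F$ over $K$ is the pointed $G$-motive
\[
\phi(F)=\Cone\big(M(V_F)\to R\big).
\]
If we forget the action, a point of $V_F$ gives a splitting $M(V_F)=R\oplus\phi(F)[-1]$. In particular $H_i(\phi(F))=\widetilde H_{i-1}(V_F,R)$.

\begin{proposition}\label{degree}
Suppose that $D^j(\phi(F))=0$, and let $h$ be the hyperplane class. If $mh^j=0$ in $\CH^j(U_F)$, then $d$ divides $m$.
\end{proposition}

\begin{proof}
With integral coefficients, $\ZZ(1)[1]$ is the sheaf $\Gm$ \cite[Lecture 4]{MVW}. After reduction modulo $d$, this gives a functorial first Chern class
\[
c_1:\Pic^G(W)\to\Hom_G(M(W),R(1)[2])
\]
on smooth $G$-varieties. When $W$ is a point, it is the connecting isomorphism $H^1(G,K^*)\to H^2(G,\mu_d)$ of the Kummer sequence. So $\theta=c_1(\chi)$ is a generator for any faithful character $\chi$. By periodicity, $\theta^j$ generates $\Hom_G(R,R(j)[2j])$.

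The pull-back of $\mathcal O(1)$ by the invariant map $V_F\to U_F$ is the trivial bundle, linearized by a faithful character $\chi$. Hence $h^j$ and $\theta^j$ have the same image in $\Hom_G(M(V_F),R(j)[2j])$. If $mh^j=0$, then $m\theta^j$ vanishes on $M(V_F)$, so it extends to the cone $\phi(F)$. The hypothesis gives $m\theta^j=0$.
\end{proof}

\subsection{Sums of forms}

We only need one direction of a motivic Thom--Sebastiani theorem.

\begin{proposition}\label{TS}
There is a pointed morphism $\phi(F)\otimes\phi(F')\to\phi(F\oplus F')$ whose realization is induced by the map of Theorem \ref{join}.
\end{proposition}

\begin{proof}
The source is the cone of $P\to R$, where $P$ is the pushout of
\[
M(V_F)\longleftarrow M(V_F\times V_{F'})\longrightarrow M(V_{F'}).
\]
So we need an equivariant morphism $P\to M(V_{F\oplus F'})$ over $R$. Both $V_F$ and $V_{F'}$ embed in $V_{F\oplus F'}$. The two resulting maps from $V_F\times V_{F'}$ are the restrictions of \eqref{mu} to the points $(1,0)$ and $(0,1)$ of $\Phi$. It remains to give a homotopy between them.

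By Theorem \ref{motives}.3, the arc $\alpha$ defines a homotopy between the two morphisms $R\to M(\Phi)$ given by these points. It lies over $R$, since $\RHom(R,R)=R$. We tensor it with $M(V_F\times V_{F'})$ and compose with $\mu$. The result is equivariant because $G$ acts trivially on $\Phi$. Its realization is the join map by construction.
\end{proof}

\subsection{Families over a curve}

Let $T$ be a smooth curve over $K$ with a morphism to $S_N$, written $t\mapsto F_t$. Let $V_T\subset\AA^N\times T$ be the corresponding smooth family, and set
\[
\phi(T)=\Cone\big(M(V_T)\to M(T)\big).
\]
Its homology is that of the pair $(\CC^N\times T(\CC),V_T(\CC))$. Each $t\in T(K)$ gives a morphism $\phi(F_t)\to\phi(T)$, and a base point $R\to M(T)\to\phi(T)$.

The next statement spreads a class from the generic fiber to a whole curve, including the points where the form is singular.

\begin{proposition}\label{spread}
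Let $f:\AA^1_K\to S_N$ be a nonzero morphism. Let $t\in\CC$ be transcendental over $K$, and let $K'\subset\CC$ be the algebraic closure of $K(t)$. Let $A$ be a pointed geometric $G$-motive over $K$. Then there are a smooth connected curve $T$ and a finite surjective morphism $T\to\AA^1_K$ such that
\[
D^j\big(\phi(f(t))\otimes A_{K'}\big)\subset D^j\big(\phi(T)\otimes A\big),
\]
where $\phi(T)$ is pointed by any $t_0\in T(K)$.
\end{proposition}

\begin{proof}
Let $T$ run over the normalizations of $\AA^1_K$ in the finite subextensions of $K'/K(t)$. Let $W\to\AA^1_K$ be smooth, with base changes $W_T$ to $T$ and $W_{K'}$ to $\mathrm{Spec}\,K'$. We claim that for every geometric motive $A$, the restriction
\begin{equation}\label{colimit}
\varinjlim_T\Hom\big(M(W_T)\otimes A,R(j)[i]\big)\longrightarrow\Hom\big(M(W_{K'})\otimes A_{K'},R(j)[i]\big)
\end{equation}
is bijective for all $i$.

The motives $A$ with this property form a thick subcategory. So we may assume that $A$ is the motive of a smooth variety, and absorb this variety into $W$. Bloch's localization theorem \cite{bloch} gives long exact sequences
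\[
\cdots\to\bigoplus_{x\in T(K)}\CH^{j-1}(W_x,m;R)\to\CH^j(W_T,m;R)\to\CH^j(W_{K(T)},m;R)\to\cdots
\]
They are compatible with flat pull-back along the maps $T'\to T$. If $x'\in T'$ lies over $x$, then $W_{x'}=W_x$, and the corresponding component of the pull-back is the multiplication by the ramification index. By adjoining a $d$-th root of a uniformizer at $x$, we can make all the indices over $x$ divisible by $d$. Hence the colimit of the left-hand terms is zero. The colimit of the right-hand terms is $\CH^j(W_{K'},m;R)$. This proves the claim.

By Theorem \ref{motives}.1, the groups in \eqref{colimit} vanish when $i$ is below a bound depending only on $A$. So when $G$ acts on $A$, and on $W$ over $\AA^1_K$, the claim also holds with $\Hom_G$ in place of $\Hom$.

We apply it to $W=V_{\AA^1}$ and to $W=\AA^1$, and take cones. We find that any class $\xi\in\Hom_G(\phi(f(t))\otimes A_{K'},R(j)[2j])$ comes from a class $\xi_T$ on $\phi(T)\otimes A$, for some $T$. Choose $\xi$ such that $e^*\xi$ generates $D^j(\phi(f(t))\otimes A_{K'})$. The pull-back of $\xi_T$ by $M(T)\to\phi(T)\otimes A$ agrees over $K'$ with the constant class $e^*\xi$. By the injectivity of \eqref{colimit} for $W=\AA^1$ and the motive $R$, the two classes agree on $M(T)$ after enlarging $T$. Restricting to $t_0$, we get $e^*\xi_T=e^*\xi$.
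\end{proof}

\section{The model: a degenerate form in few variables}\label{model}

We choose integers $a$ and $c$ as in Table \ref{table}, so that $2\leq a<d$, and we let
\[
N=a+1+(c-1)d,\qquad w=N-1-c,\qquad \eps=\frac{2w-N}{2N(2w+1)}.
\]
What matters is that $N$ is even and that $w>N/2$.

\begin{table}[h!bt]
\begin{center}
\caption{The numerical data of the model.}\label{table}
\smallskip
\begin{tabular}{cccccc}\toprule
$d$ & $a$ & $c$ & $N$ & $w$ & $\eps$\\ \midrule
$3$ & $2$ & $4$ & $12$ & $7$ & $1/180$\\
$4$ & $3$ & $2$ & $8$ & $5$ & $1/88$\\
$5$ & $4$ & $2$ & $10$ & $7$ & $1/75$\\
$\geq 6$ & $5$ & $1$ & $6$ & $4$ & $1/54$\\ \bottomrule
\end{tabular}
\end{center}
\end{table}

Our model is the form $E=E_1\oplus\cdots\oplus E_c\in S_N$, where
\[
E_1=x^{d-a}z_1\cdots z_a-x^d,\qquad E_\nu=z_1\cdots z_d\quad(2\leq\nu\leq c),
\]
each summand having its own variables.

\subsection{A cycle of large weight}

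The \emph{norm} of a homology class $\gamma$ of a Milnor fiber is the class $\sum_{g\in G}g\gamma$.

\begin{proposition}\label{cycle}
There is a class $\gamma\in H_{N-1}(V_E,\ZZ)$ such that:
\begin{enumerate}
\item its reduction in $H_N(\phi(E))$ is divisible by $\tau^w$ in $\DM(\overline\QQ)$;
\item for $F\in S_N^\circ$ close to $E$, the nearby class in $H_{N-1}(V_F,\ZZ)$ has indivisible norm.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct a class $\gamma_\nu$ for each summand. For $\nu\geq 2$, we have $V_{E_\nu}\simeq\Gm^{d-1}$. Let $\TT_\nu$ be its maximal compact torus, and let $\gamma_\nu=[\TT_\nu]$. This class is $G$-invariant. Since $M(\Gm)=R\oplus R(1)[1]$, its reduction is divisible by $\tau^{d-1}$.

On $V_{E_1}$ the coordinate $x$ is invertible. In the coordinates $x$ and $y_i=z_i/x$, the equation becomes
\[
y_1\cdots y_a=1+x^{-d},
\]
and $G$ acts on $x$ only. Let $\Theta=\Gm^{a-1}$ and $\Sigma=\{x^d=-1\}\subset\Gm$. The open subset $y_1\cdots y_{a-1}\neq0$ of $V_{E_1}$ is $\Theta\times\Gm$. The closed subset $y_a=0$ is $\AA^{a-1}\times\Sigma$. They meet along $\Theta\times\Sigma$. So the homotopy pushout $Q$ of
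\[
\AA^{a-1}\times\Sigma\longleftarrow\Theta\times\Sigma\longrightarrow\Theta\times\Gm
\]
maps to $V_{E_1}$, both as a space and as a motive. Since $a\geq2$, we have
\[
H_a(Q,\ZZ)=H_{a-1}(\Theta,\ZZ)\otimes H_1(\CC^*,\Sigma;\ZZ).
\]
Take the product of the compact torus of $\Theta$ with an arc of the unit circle joining two consecutive points of $\Sigma$. Let $\gamma_1\in H_a(V_{E_1},\ZZ)$ be its image. The translates of the arc add up to the circle, so the norm of $\gamma_1$ is the class of the maximal compact torus $\TT_1$ of $\Theta\times\Gm$.

Let $C=\Cone(M(\Sigma)\to M(\Gm))$, whose homology lies in degree one. The motive of $Q$ is
\[
M(\Gm)\oplus\bigoplus_{i=1}^{a-1}C(i)[i]^{\oplus\binom{a-1}{i}}.
\]
Only the summand $C(a-1)[a-1]$ has homology in degree $a$. By Lemma \ref{twist}, the reduction of $\gamma_1$ is divisible by $\tau^{a-1}$.

Let $\gamma$ be the image of the join of $\gamma_1,\dots,\gamma_c$. Since $(a-1)+(c-1)(d-1)=w$, statement 1.\ follows from Proposition \ref{TS}.

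It is enough to check 2.\ for some nonsingular forms arbitrarily close to $E$. For $\kappa>0$, let
\[
E_\nu^\kappa=E_\nu-\kappa\sum_iz_i^d.
\]
After rescaling the $z_i$, this form tends to a Fermat form as $\kappa\to\infty$. So it is nonsingular for all but finitely many $\kappa$. It is nonpositive on the boundary of the real positive orthant. Hence the intersection $\Delta_\nu$ of $V_{E_\nu^\kappa}$ with the closed orthant is a properly embedded oriented submanifold of $V_{E_\nu^\kappa}$, of half its real dimension and without boundary.

The torus $\TT_\nu$ meets the closed orthant at one point only. This is the point $(x,z)=(1,\dots,1,2)$ for $\nu=1$, and $(1,\dots,1)$ for $\nu\geq2$. At this point $\TT_\nu$ is transverse, in $V_{E_\nu}$, to the real locus. So for small $\kappa$, the nearby class of $[\TT_\nu]$ has intersection number $\pm1$ with $\Delta_\nu$, and is therefore indivisible.

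Finally, let $F=E_1^\kappa\oplus\cdots\oplus E_c^\kappa$. Under Theorem \ref{join}, the nearby class of $\gamma$ is the tensor product of the nearby classes of the $\gamma_\nu$. All the factors but the first are $G$-invariant. So its norm is the tensor product of the nearby classes of the $[\TT_\nu]$, which is indivisible.
\end{proof}

\subsection{Its monodromy orbit}

\begin{proposition}\label{orbit}
Let $F\in S_N^\circ$, let $H=H_{N-1}(V_F,\ZZ)$, and let $\beta\in H$ have indivisible norm. Let $H'\subset H/dH$ be the subgroup generated by the translates of $\beta$ under $G$ and $\pi_1(S_N^\circ,F)$. Then $H'$ contains $(H/dH)^G$.
\end{proposition}

\begin{proof}
We first identify the coinvariants $H_G$. The space $V_F$ is $(N-2)$-connected, and $H_N(G,\ZZ)=0$ because $N$ is even. So the spectral sequence of the covering $V_F\to U_F$, together with \eqref{tube}, gives an exact sequence
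\[
0\to H_G\to\Lambda^\vee\to H_{N-1}(G,\ZZ)=\ZZ/d\to0 .
\]
The monodromy commutes with $G$, so it acts trivially on the last term. Hence $H_G$ contains $(s_\delta-1)\Lambda^\vee$ for every vanishing cycle $\delta$. This subgroup is $\ZZ\delta$, since $\delta$ is indivisible in $\Lambda$. Thus $H_G$ contains $\Lambda$. Both have index $d$ in $\Lambda^\vee$, so $H_G=\Lambda$.

Let $\bar\beta\in\Lambda$ be the image of $\beta$. The transfer $H_{N-1}(U_F,\ZZ)\to H$ sends $\bar\beta$ to the norm of $\beta$. So $\bar\beta$ is indivisible in $\Lambda^\vee$. In other words, the integers $\bar\beta\cdot\delta$ have no common factor when $\delta$ runs over the vanishing cycles.

Let $\Lambda'\subset\Lambda$ be the span of the monodromy orbit of $\bar\beta$. It contains
\[
s_\delta\bar\beta-\bar\beta=\mp(\bar\beta\cdot\delta)\delta .
\]
By Theorem \ref{lefschetz}, it then contains $(\bar\beta\cdot\delta)\delta'$ for any two vanishing cycles $\delta,\delta'$. Hence it contains every $\delta'$, and $\Lambda'=\Lambda$.

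It follows that the finite $G$-module $(H/dH)/H'$ has zero coinvariants. If $g$ generates $G$, then $g-1$ is surjective on this module, hence injective. So the module has no nonzero invariant, which is our claim.
\end{proof}

All these translates can be reached along a single curve.

\begin{lemma}\label{curve}
There are an integer $r>0$ and a morphism $f:\AA^1\to S_N$, defined over $\QQ$, such that $f(0)\in S_N^\circ$, $f(r)=E$, and the map $\pi_1(f^{-1}(S_N^\circ),0)\to\pi_1(S_N^\circ,f(0))$ is surjective.
\end{lemma}

\begin{proof}
By Zariski's theorem \cite{lamotke}, the surjectivity holds for a general line $t\mapsto F+tF'$. We take such a line with rational coefficients and $F$ nonsingular, and we choose finitely many loops in it, based at $0$, which generate $\pi_1(S_N^\circ,F)$. Let
\[
f(t)=F+tF'+(t/r)^2(E-F-rF').
\]
Then $f(0)=F$ and $f(r)=E$. As $r\to\infty$, the map $f$ converges to the line uniformly on compact sets. So for large $r$, the images of our loops lie in $S_N^\circ$ and keep their homotopy classes.
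\end{proof}

\section{The geometry of a sum of independent forms}\label{sums}

We keep the notation of Section \ref{model}, and we fix $f$ as in Lemma \ref{curve}.

\subsection{A Tate substitute for the generic form}

Let $\vartheta\in\Hom_G(R,R[N])=H^N(G,R)$ be a generator. We define the $G$-motive $B$ over $\overline\QQ$ as the pushout of
\[
R[N]\longleftarrow RG\,[N]\stackrel{\tau^w}{\longrightarrow}RG(w)[N],
\]
where the first arrow is the augmentation. It is pointed by the composite of $\vartheta$ and $R[N]\to B$. If $I\subset RG$ is the augmentation ideal, there is an exact triangle
\begin{equation}\label{triangle}
RG(w)[N]\longrightarrow B\longrightarrow I[N+1].
\end{equation}
So $B$ has a part of weight $w$ in degree $N$, and a part of weight zero in degree $N+1$.

\begin{proposition}\label{substitute}
Let $K\subset\CC$ be algebraically closed. Let $T\to\AA^1_K$ be a finite surjective morphism from a smooth connected curve, and map $T$ to $S_N$ through $f$. Point $\phi(T)$ by a point $t_0$ over $0$. Then there is a pointed morphism $B_K\to\phi(T)$.
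\end{proposition}

\begin{proof}
Let $F=f(0)$ and $H=H_{N-1}(V_F,\ZZ)$. The only homology group of $\phi(F)$ is $H/dH$, in degree $N$. Hence
\[
\Hom_G(R[N],\phi(F))=(H/dH)^G,\qquad \Hom_G(R,\phi(F))=H^N(G,H/dH).
\]
Composition with $\vartheta$ maps the first group onto the second, because $G$ is cyclic and $N$ is even. So the base point of $\phi(F)$ is $u\circ\vartheta$ for some $u\in(H/dH)^G$. Let $u_T:R[N]\to\phi(T)$ be the image of $u$ under the map given by $t_0$. We claim that $u_T$, if we forget the action, is divisible by $\tau^w$.

Consider a path $\lambda:[0,1]\to\CC$ from $0$ to $r$ which stays in $f^{-1}(S_N^\circ)$ except at its endpoint. Take the nearby classes of the class $\gamma$ of Proposition \ref{cycle}, and transport them back along $\lambda$. We get a class $\gamma_\lambda\in H$ with indivisible norm. By Lemma \ref{curve}, the set of all the $\gamma_\lambda$ is stable under $\pi_1(S_N^\circ,F)$. By Proposition \ref{orbit}, $u$ is thus an integral combination of the reductions of classes $g\gamma_\lambda$, with $g\in G$. Since $G$ acts on $\phi(T)$ by morphisms of motives, it suffices to prove the claim for the image of each $\gamma_\lambda$.

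Let $V_\lambda\subset\CC^N\times[0,1]$ be the pull-back of the family of Milnor fibers by $\lambda$. By construction, $\gamma_\lambda$ and $\gamma$ define the same class in
\[
H_{N-1}(V_\lambda,\ZZ)=H_N(\CC^N\times[0,1],V_\lambda;\ZZ).
\]
Lift $\lambda$ to a path in the branched covering $T(\CC)$, starting at $t_0$. It ends at a point $t_1$ over $r$, and $t_1\in T(K)$. The lift maps the above pair to $(\CC^N\times T(\CC),V_T(\CC))$. So the image of $\gamma_\lambda$ in $H_N(\phi(T))$ is also the image of $\gamma$ under the morphism $\phi(E)\to\phi(T)$ given by $t_1$. It is divisible by $\tau^w$ by Proposition \ref{cycle}, and the claim follows.

Write $u_T=v\circ\tau^w$, where $v:R(w)[N]\to\phi(T)$ is a morphism of the underlying motives. By adjunction, $v$ gives an equivariant morphism $RG(w)[N]\to\phi(T)$. By adjunction again, this morphism and $u_T$ have equivariantly homotopic restrictions to $RG\,[N]$. Together they define an equivariant morphism from the pushout $B_K$. It is pointed, since $u_T\circ\vartheta$ is the base point of $\phi(T)$.
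\end{proof}

The motive $B$ does not depend on the cover $T$. This is what allows us to use it repeatedly.

\begin{lemma}\label{count}
If $j<(\frac12+\eps)bN$, then $D^j(B^{\otimes b})=0$.
\end{lemma}

\begin{proof}
By \eqref{triangle}, the motive underlying $B^{\otimes b}$ is an iterated extension of motives
\[
R(w(b-s))[bN+s],\qquad 0\leq s\leq b.
\]
Suppose that one of them has a nonzero morphism to $R(j)[i]$ for some $i\leq 2j$. By Theorem \ref{motives}.2,
\[
bN+s\leq 2j\qquad\text{and}\qquad w(b-s)\leq j.
\]
Adding $w$ times the first inequality to the second, we get $(2w+1)j\geq wb(N+1)$. But
\[
\frac{w(N+1)}{2w+1}=\Big(\frac12+\eps\Big)N,
\]
so this contradicts the hypothesis. Hence $\Hom(B^{\otimes b},R(j)[i])=0$ for all $i\leq2j$, and therefore $\Hom_G(B^{\otimes b},R(j)[2j])=0$.
\end{proof}

\subsection{The degrees of subvarieties}

\begin{theorem}\label{sum}
Let $t_1,\dots,t_b\in\CC$ be algebraically independent over $\QQ$, and let
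\[
F=f(t_1)\oplus\cdots\oplus f(t_b)\in S_{bN}^\circ .
\]
If $1\leq j<(\frac12+\eps)bN$, then $h^j$ has order exactly $d$ in $\CH^j(U_F)$.
\end{theorem}

\begin{proof}
Let $K_i\subset\CC$ be the algebraic closure of $\QQ(t_1,\dots,t_i)$. For $0\leq i\leq b$, consider the pointed geometric $G$-motive over $K_i$
\[
A_i=\phi(f(t_1))\otimes\cdots\otimes\phi(f(t_i))\otimes B^{\otimes(b-i)}.
\]
For $i\geq1$ we can write $A_i=\phi(f(t_i))\otimes A_{K_i}$, where $A$ is defined over $K_{i-1}$ and $B\otimes A\simeq A_{i-1}$. Since $t_i$ is transcendental over $K_{i-1}$, Propositions \ref{spread} and \ref{substitute}, together with \eqref{monotone}, give a curve $T$ over $K_{i-1}$ such that
\[
D^j(A_i)\subset D^j(\phi(T)\otimes A)\subset D^j(A_{i-1}).
\]
With Proposition \ref{TS} and Lemma \ref{count}, we obtain
\[
D^j(\phi(F))\subset D^j(A_b)\subset\cdots\subset D^j(A_0)=D^j(B^{\otimes b})=0.
\]
Since $dh=0$ on $U_F$, Proposition \ref{degree} proves the statement over $K_b$.

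By the localization sequence, the order of $h^j$ is the greatest common divisor of the degrees of the subvarieties of $X_F$ that have codimension $j$ in $\PP^{bN-1}$. A Hilbert scheme over $K_b$ with a complex point has a $K_b$-point. So the order is the same over $\CC$.
\end{proof}

\begin{remark}
Some independence of the summands is necessary. If $b$ is even and the $t_i$ are equal in pairs, then $X_F$ contains a linear space of half its dimension. In particular, the morphism of Proposition \ref{substitute} cannot be chosen with values in the vanishing motive of a single fiber.
\end{remark}

\begin{theorem}\label{main}
Let $X\subset\PP^{n+1}$ be a very general complex hypersurface of degree $d\geq3$, and let $N,\eps$ be as in Table \ref{table}. If
\begin{equation}\label{range}
n+1-k<\Big(\frac12+\eps\Big)N\Big\lfloor\frac{n+2}{N}\Big\rfloor,
\end{equation}
then every $k$-dimensional subvariety of $X$ has degree divisible by $d$. This applies whenever $k\geq(\frac12-\eps)n+6$.
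\end{theorem}

\begin{proof}
We may assume that $k\leq n$. Let $j=n+1-k$ and $b=\lfloor(n+2)/N\rfloor$. By \eqref{range} we have $b\geq1$. Take $F$ as in Theorem \ref{sum}, and add the $d$-th powers of the remaining $n+2-bN$ variables to get a form $F'\in S_{n+2}^\circ$.

Suppose that $X_{F'}$ contains a $k$-dimensional subscheme of degree $m$. Then $mh^j=0$ in $\CH^j(U_{F'})$. We pull this relation back to the linear section $U_F$, and Theorem \ref{sum} shows that $d$ divides $m$.

The hypersurfaces containing a subscheme with a given Hilbert polynomial form a closed subset of $\PP(S_{n+2})$, since the relative Hilbert scheme is proper. If this polynomial corresponds to dimension $k$ and to a degree not divisible by $d$, the subset misses $X_{F'}$. A very general hypersurface lies outside these countably many proper closed subsets.

For the last assertion, note that $bN\geq n+3-N\geq n-9$ and that $9(\frac12+\eps)<5$. So $k\geq(\frac12-\eps)n+6$ implies
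\[
j\leq\Big(\frac12+\eps\Big)n-5<\Big(\frac12+\eps\Big)bN. \qedhere
\]
\end{proof}

\section{On the integral Hodge conjecture}\label{last}

Let $X\subset\PP^{n+1}$ still be very general of degree $d\geq 3$.

\begin{corollary}\label{hodge}
Let $k<n/2$ satisfy \eqref{range}. Then the integral Hodge classes in $H^{2n-2k}(X,\ZZ)$, modulo the algebraic ones, form a cyclic group of order $d$. In particular, the integral Hodge conjecture for $X$ fails in at least $\eps n-7$ degrees.
\end{corollary}

\begin{proof}
By the Lefschetz hyperplane theorem, the degree identifies $H^{2n-2k}(X,\ZZ)=H_{2k}(X,\ZZ)$ with $\ZZ$. Linear sections generate the subgroup $d\ZZ$, so all classes are Hodge classes. By Theorem \ref{main} there are no other algebraic classes. The interval $[(\frac12-\eps)n+6,\,n/2)$ contains at least $\eps n-7$ integers.
\end{proof}

\begin{example}
Take $d=6$ and $n=598$, so that $b=100$. Then \eqref{range} holds for $k\geq288$. So the integral Hodge conjecture fails for the very general sextic of this dimension for cycles of each dimension from $288$ to $298$. For the very general cubic of dimension $1798$, it fails for cycles of each dimension from $890$ to $898$.
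\end{example}

The result can also be read on the affine variety $U=\PP^{n+1}\setminus X$, which has the homotopy type of a complex of dimension $n+1$. The powers $h^j$ vanish in cohomology as soon as $2j>n+1$. In the Chow ring of $U$ they keep order $d$ for all $1\leq j\leq(\frac12+\eps)n-5$.

\begin{remark}
We do not claim that the values of $\eps$ are optimal. The method also says nothing about Fano hypersurfaces of small dimension, such as the quartic and quintic fivefolds mentioned in \cite{voisin26}. At the other end, $X$ contains linear spaces of dimension of order $n^{1/(d-1)}$, and up to that dimension the classes of degree one are algebraic. We do not know where the transition occurs between the two ranges.
\end{remark}

\end{document}
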